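# Superlinear Query Complexity in Symmetric Submodular Minimization

Claude

*Autonomous unpublished manuscript*

**Abstract.** How many function values are needed to find a nontrivial minimizer of a symmetric submodular function on $n$ elements? The best known lower bound is $2n-2$, and it has been open whether any superlinear bound holds. We prove that every deterministic algorithm needs $\Omega(n\log n/\log\log n)$ queries, already for the minimum cut of a weighted hypergraph. We also prove that approximating the minimum within any constant factor below $2$ needs $\Omega(n(\log\log n)^2)$ queries, even for integer-valued functions bounded by $n^3$. Both proofs start from a principle of data informativeness: observations that determine an optimal decision must capture every direction that can change it. We construct instances with only linearly many such directions, and show that locating them is expensive.

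**Keywords:** Submodular Minimization, Minimum Cut, Hypergraphs, Query Complexity, Data Informativeness

## 1. Introduction

Many partitioning problems ask for the cheapest way to split a set in two. The cost may be the weight of a graph cut, the weight of a hypergraph cut, or the mutual information between two groups of variables. Each of these costs is symmetric and submodular. Queyranne (1998) showed that every such function can be minimized over nontrivial sets with $O(n^3)$ evaluations.

Much less is known about how many evaluations are necessary. Graur et al. (2020) proved a lower bound of $3n/2-2$ for deterministic algorithms, and Lee et al. (2021) raised it to $2n-2$. As Chakrabarty and Liao (2026) point out, no $\omega(n)$ bound is known. This paper proves one.

Our starting point is the characterization of sufficient data by Bennouna et al. (2026). They consider a linear program whose cost lies in a relatively open convex set. A fixed collection of linear observations determines the optimal solutions exactly when, together with prior knowledge, it spans every edge direction along which two optimal solutions can tie. Necessity follows from a perturbation: at a tie, an unobserved direction changes the decision without changing the data. Two distinctions explain how we obtain a superlinear bound from this argument.

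*Counting directions vs. locating them.* The usual conclusion is that the number of queries is at least the dimension spanned by the tied solutions. For graph cuts this dimension is at most $2n-3$ (Lee et al. 2021). We keep the dimension linear and hide *which* solutions are tied. Identifying them takes about $n\log n$ bits.

*Precision vs. information.* An exact function value can carry arbitrarily many bits, so hiding information is not enough. We need a family of functions flexible enough that an adversary can choose exact answers which reveal very little.

**An Illustrating Example.** Take an unknown perfect matching with unit weights. It has $\Theta(n\log n)$ bits of entropy, yet $O(n)$ queries for the number of edges inside a set recover it (Grebinski and Kucherov 2000). The count for a random set fluctuates by about $\sqrt n$, so each answer carries $\Theta(\log n)$ bits. Now add hyperedges that are unions of matched pairs. Their weights can be chosen to cancel almost all of this fluctuation, while every matched pair remains a minimum cut. The algorithm must still find the matching, but it learns only $O(\log\log n)$ bits per query.

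**Contributions.** All our results concern deterministic, adaptive algorithms with unlimited computation.

- **Exact Minimization.** Minimum cut in weighted hypergraphs requires $\Omega(n\log n/\log\log n)$ cut queries (Theorem 1). The bound also holds for the stronger oracle that returns the weight inside a set.
- **Approximate Minimization.** A $(2-\varepsilon)$-approximation requires $\Omega(\varepsilon^2n(\log\log n)^2)$ queries, even for symmetric submodular functions with values in $\{0,\dots,n^3\}$ (Theorem 3). Superlinearity therefore does not depend on large weights or exact ties.
- **Applications.** The first bound persists for hypergraphs with at most $n\ln n$ hyperedges. The second method gives a superlinear bound for approximating all-pairs minimum cuts in ordinary graphs from arbitrary linear queries (Section 5).

### 1.1. Related Work

**Algorithms.** The best known deterministic bound for symmetric functions remains $O(n^3)$; see Fox and Woodruff (2026). With randomization, isolating cuts (Chekuri and Quanrud 2021) combined with Jiang (2021) give $\widetilde O(n^2)$. For graphs, $\widetilde O(n)$ randomized cut queries suffice (Rubinstein et al. 2018, Mukhopadhyay and Nanongkai 2020). Lee (2026) gives a deterministic $\widetilde O(n^{3/2})$ algorithm for weighted graphs.

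**Lower Bounds.** The closest earlier work is the cut dimension method of Graur et al. (2020), which already uses the perturbation argument for minimum cuts. The same paper proves a quadratic bound for nontrivial minimization without symmetry. For general submodular minimization, Chakrabarty et al. (2022) prove an $\Omega(n\log n)$ bound using hidden pairs and exponentially separated scales, two features that our first construction shares. Neither superlinear bound applies to symmetric functions. Ye et al. (2026) study sufficiency at a single cost vector, which is the relevant notion for adaptive algorithms.

**Limiting What Answers Reveal.** Predicting linear statistics by multiplicative weights, and paying only for mistakes, comes from Hardt and Rothblum (2010). Counting transcripts to control an adaptive analyst comes from Dwork et al. (2015). Our second proof uses a form of the exponential mechanism (McSherry and Talwar 2007) and leave-one-out divergences (Feldman and Steinke 2018). It is also related to lower bounds for adaptive sparse recovery (Price and Woodruff 2013), where the noise is fixed before the queries are made.

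## 2. Problem Formulation

Let $|V|=n$. A function $f:2^V\to\mathbb R$ is *symmetric* if $f(S)=f(V\setminus S)$ for all $S$. It is *submodular* if
$$f(S+a)+f(S+b)\ge f(S)+f(S+a+b)\qquad\text{for all }S\text{ and distinct }a,b\notin S. \tag{1}$$
The task is
$$\mathrm{opt}(f)=\min_{\varnothing\ne S\subsetneq V}f(S). \tag{2}$$

**Uncertainty Model.** A weighted hypergraph assigns a weight $w_e\ge0$ to each $e\subseteq V$ with $|e|\ge2$. Its cut function $\mathrm{cut}_w(S)$ is the total weight of the hyperedges meeting both $S$ and $V\setminus S$. This function is symmetric and submodular. It is linear in $w$, so (2) becomes a linear optimization problem with unknown nonnegative cost $w$.

**Data Collection Model.** A *value query* returns $f(S)$. For hypergraphs we call it a *cut query*. An *additive query* returns $\mathrm{in}_w(S)=\sum_{e\subseteq S}w_e$. Since
$$\mathrm{cut}_w(S)=\mathrm{in}_w(V)-\mathrm{in}_w(S)-\mathrm{in}_w(V\setminus S), \tag{3}$$
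any $k$ cut queries can be simulated with $2k+1$ additive queries. The *transcript* of a run is its sequence of queries and answers.

**Definition 1 (Solving the Task).** An algorithm *$\alpha$-approximates* (2) if it always returns a nontrivial set of value at most $\alpha\,\mathrm{opt}(f)$, or if it always returns a number in $[\mathrm{opt}(f),\alpha\,\mathrm{opt}(f)]$. It *solves* (2) when $\alpha=1$.

For hypergraphs, the perturbation argument takes a strong form. No combination of other queries can replace the query to a tied cut.

**Proposition 1 (Tied Cuts Must Be Queried).** *Suppose that $w_e\ge1$ for all $e$, and let $R$ be a minimum cut with $|R|\ge2$. There is a hypergraph $w'$ with*
$$\mathrm{in}_{w'}(S)=\mathrm{in}_w(S)+\mathbf 1\{S=R\}\qquad\text{for all }S\subseteq V.$$
*Consequently, on input $w$, an algorithm that solves (2) with additive queries must query $R$ or return one of $R$ and $V\setminus R$.*

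From now on $n=2m$ and $V=\{u_1,\dots,u_m,v_1,\dots,v_m\}$. The asymptotic bounds extend to odd $n$ by attaching one more element with a sufficiently heavy edge.

## 3. A Lower Bound for Exact Minimization

### 3.1. Hypergraphs with Hidden Ties

A permutation $\pi$ of $[m]$ defines the pairs $P_i=\{u_i,v_{\pi(i)}\}$. Let
$$T_\pi(S)=\{i:P_i\subseteq S\}$$
record the pairs contained in $S$.

**Definition 2 (Height).** A *height* is a function $h:2^{[m]}\to\mathbb Z$ that is strictly increasing under inclusion and satisfies $h(T)=3|T|$ whenever $|T|\in\{0,1,m-1\}$.

**Proposition 2.** *Let $m\ge3$ and $\Lambda=4^n$. For every permutation $\pi$ and height $h$, there is a hypergraph $w(\pi,h)$ with positive integer weights such that*
$$\mathrm{in}_{w(\pi,h)}(S)=\Lambda^{h(T_\pi(S))}+2^{|S|}-|S|-2. \tag{4}$$
*Its minimum cuts are exactly $P_1,\dots,P_m$ and their complements.*

Exponentiation removes the need to maintain submodularity. The adversary only has to keep its answers consistent with some height.

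### 3.2. Answering Queries with Little Information

Write $d(T,T')=|T\triangle T'|$. When the $j$th query contains the pairs indexed by $T_j$, the adversary reports a height $3|T_j|+e_j$. It chooses integer offsets $e_j$ satisfying
$$|e_j-e_l|\le2\sqrt{d(T_j,T_l)}\qquad\text{for all }j,l. \tag{5}$$
Because the square root is strictly concave, this condition always leaves room for the next answer.

**Lemma 1 (Room to Answer).** *Suppose that a nonempty finite family $(T_j,e_j)$ with integer offsets satisfies (5). Let $T\subseteq[m]$ and $d_0=\min_jd(T,T_j)$. The real numbers $e$ for which adding $(T,e)$ preserves (5) form a closed interval. It has length at least $\sqrt{d_0}$ and contains an integer.*

This room has the same order as the random fluctuation in the number of pairs gained or lost relative to the nearest earlier query. The adversary uses it to round each answer to a coarse grid. The grid and a prediction of the answer can be computed from a short description that does not identify $\pi$.

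**Proposition 3 (Few Transcripts).** *Let $m$ be sufficiently large, and fix a deterministic algorithm making $k\le m\ln m$ additive queries. One can assign a height $h_\pi$ to each permutation $\pi$ so that the inputs $w(\pi,h_\pi)$ produce at most*
$$\exp(4m)\,(133\ln^2m)^k$$
*different transcripts.*

By Propositions 1 and 2, the transcript of a correct algorithm contains all but at most one of the pairs. There must therefore be nearly as many transcripts as permutations.

**Theorem 1.** *Every deterministic algorithm that solves minimum cut in weighted hypergraphs on $n$ vertices makes, in the worst case, at least*
$$\left(\tfrac14-o(1)\right)\frac{n\ln n}{\ln\ln n}$$
*additive queries. In particular, hypergraph minimum cut with cut queries, and symmetric submodular minimization with value queries, require $\Omega(n\log n/\log\log n)$ queries.*

The analysis of this family is tight up to the factor $\log\log n$. For $B\subseteq\{v_1,\dots,v_m\}$, the additive query $\{u_i\}\cup B$ shows whether $B$ contains the partner of $u_i$. Binary search then finds all pairs with $O(n\log n)$ queries.

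## 4. A Lower Bound for Approximate Minimization

The weights in Theorem 1 have up to $O(n^2)$ bits, and the perturbation changes the optimum by a tiny fraction. We now give a second construction with small values and a constant gap.

### 4.1. Functions with a Hidden Small Value

View a doubly stochastic $m\times m$ matrix $w$ as a bipartite graph in which $u_iv_j$ has weight $w_{ij}$. Define
$$f_w(S)=\lfloor n^2\,\mathrm{cut}_w(S)\rfloor+n^2\min\{|S|,\,n-|S|,\,2\}+|S|(n-|S|).$$
For $R=\{u_i,v_j\}$, obtain $f_{w,R}$ from $f_w$ by subtracting $n^2$ at $R$ and at $V\setminus R$.

**Proposition 4.** *For $n\ge6$, both $f_w$ and $f_{w,R}$ are symmetric and submodular, with values in $\{0,\dots,n^3\}$. Moreover,*
$$\mathrm{opt}(f_w)\ge2n^2,\qquad f_{w,R}(R)\le n^2(3-2w_{ij})+2n.$$

An entry of $w$ close to $1$ thus marks a pair whose value can be nearly halved without changing the value of any other bipartition. An approximation algorithm has to locate all such entries.

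### 4.2. Locating Large Entries

A *linear query* returns $\langle a,w\rangle$ for an arbitrary real matrix $a$. We assume that algorithms depend measurably on these real answers. This is automatic in Theorem 3, where the answers are integers.

**Theorem 2.** *There is an absolute constant $c>0$ with the following property. Fix $\delta\in(0,1)$ and let $m$ be sufficiently large. Suppose that a deterministic algorithm makes at most $c\,\delta^2m(\ln\ln m)^2$ linear queries to a doubly stochastic $m\times m$ matrix, and then lists at most $m\ln m$ positions. Then on some input it misses an entry of size at least $1-\delta$.*

The adversary keeps the convex set of consistent matrices close to a hidden partial matching. Each answer shrinks this set. The next lemma controls both the resulting increase in distance and how much that increase depends on any one hidden edge.

**Lemma 2.** *Let $K'\subseteq K$ be nonempty closed convex subsets of a Euclidean space, and put*
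$$D(y)=\operatorname{dist}(y,K')^2-\operatorname{dist}(y,K)^2.$$
*Then $D$ is continuously differentiable, $\|\nabla D\|^2\le4D$, and $\sqrt D$ is $1$-Lipschitz.*

Combining Theorem 2 with Proposition 4 gives our second main result.

**Theorem 3.** *There is an absolute constant $c'>0$ such that, for every $\varepsilon\in(0,1)$ and all sufficiently large even $n$, the following holds. Every deterministic algorithm that $(2-\varepsilon)$-approximates (2) for symmetric submodular functions with values in $\{0,\dots,n^3\}$ makes at least $c'\varepsilon^2n(\ln\ln n)^2$ value queries in the worst case.*

## 5. Applications

### 5.1. Hypergraphs with Few Hyperedges

The hypergraphs of Proposition 2 use every possible hyperedge. The proof, however, depends on only a few linear functions of their weights.

**Corollary 1.** *Theorem 1 holds even if the input is promised to have at most $n\ln n$ hyperedges of positive weight.*

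### 5.2. All-Pairs Minimum Cuts in Graphs

In a doubly stochastic graph, the endpoints of an edge of weight close to $1$ are much better connected to each other than to any other vertex. Approximate connectivities therefore reveal all such edges.

**Corollary 2.** *Fix $\alpha\ge1$. Every deterministic algorithm that estimates all minimum $s$–$t$ cut values of a weighted graph within a factor $\alpha$ makes $\Omega(\alpha^{-2}n(\log\log n)^2)$ linear queries.*

## 6. Conclusion: Limitations, Extensions and Open Problems

We have shown that a linear number of queries does not suffice for deterministic symmetric submodular minimization, even if a factor of $2-\varepsilon$ is tolerated. We have not determined the exact complexity. Three questions remain.

1. *Larger bounds.* Is $n^{1+\Omega(1)}$ necessary? Our hidden structures have only $O(n\log n)$ bits, so such a bound would need a different construction.
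2. *Randomization.* Both adversaries choose the function in response to the queries. Our proofs give no superlinear bound for randomized algorithms.
3. *Graphs.* For a single global minimum cut of a weighted graph, we do not improve on $2n-2$. Propositions 1 and 4 change the value of one bipartition and no other, which graphs do not allow.

## Appendix A. Proofs for Section 2

### A.1. Proof of Proposition 1

Set $w'_e=w_e+(-1)^{|e\setminus R|}$ for $e\supseteq R$, and $w'_e=w_e$ otherwise. Then $w'\ge0$, and
$$\mathrm{in}_{w'}(S)-\mathrm{in}_w(S)=\sum_{R\subseteq e\subseteq S}(-1)^{|e\setminus R|}=\mathbf 1\{S=R\}.$$
By (3), the cut $\{R,V\setminus R\}$ loses one unit and all other cuts keep their values. It is therefore the unique minimum cut of $w'$, and the minimum value has changed.

An algorithm that does not query $R$ has the same transcript and output on $w$ and $w'$. It can be correct on both only by returning $R$ or its complement. ∎

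## Appendix B. Proofs for Section 3

### B.1. Proof of Proposition 2

Put $G(T)=\Lambda^{h(T)}-1$. Then $G(\varnothing)=0$, and $G(T')\le G(T)/\Lambda$ whenever $T'\subsetneq T$. For nonempty $T$, define integers recursively by
$$g(T)=G(T)-\sum_{\varnothing\ne T'\subsetneq T}g(T').$$
By induction $0\le g(T)\le G(T)$, because the sum lies between $0$ and $2^mG(T)/\Lambda$.

Give every hyperedge weight $1$, and add $g(T)$ to the weight of $\bigcup_{i\in T}P_i$. Then
$$\mathrm{in}_w(S)=G(T_\pi(S))+2^{|S|}-|S|-1,$$
which is (4).

By (3), minimum cuts maximize the score $\mathrm{in}_w(S)+\mathrm{in}_w(V\setminus S)$. Let $H=\Lambda^{3(m-1)}-1$. There are three cases.

- All pairs $P_i$ have the same score, which is at least $H+\Lambda^3-1>H+2^n$.
- Every singleton has score less than $H+2^n$.
- In any other nontrivial bipartition, neither side is contained in a pair. Both sides then belong to $\mathcal O=\{S:|T_\pi(S)|\le m-2\}$, and the score is at most
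$$\sum_{S\in\mathcal O}\mathrm{in}_w(S)\le2^n\left(H/\Lambda+2^n\right)<H-1. \tag{6}$$

Hence the pairs and their complements are exactly the minimum cuts. ∎

### B.2. Proof of Lemma 1

Write $d_j=d(T,T_j)$. The admissible offsets form the set $\bigcap_j[e_j-2\sqrt{d_j},\,e_j+2\sqrt{d_j}]$. For all $j,l$, condition (5) and the triangle inequality give
$$(e_j+2\sqrt{d_j})-(e_l-2\sqrt{d_l})\ge2\left(\sqrt{d_j}+\sqrt{d_l}-\sqrt{d_j+d_l}\right).$$
The right side is nondecreasing in $d_j$ and in $d_l$, so it is at least $2(2-\sqrt2)\sqrt{d_0}\ge\sqrt{d_0}$. The intersection is thus a nonempty interval of at least this length. If $d_0\ge1$, it contains an integer. If $d_0=0$, it consists of one of the integers $e_j$. ∎

### B.3. Proof of Proposition 3

Fix $\pi$ and put $\lambda=\ln m$.

**A predictor.** We maintain a row-stochastic $m\times m$ matrix $z$, initially with all entries $1/m$. For $F\subseteq[m]^2$, let
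$$a(F)=|\{i:(i,\pi(i))\in F\}|,\qquad z(F)=\sum_{(i,j)\in F}z_{ij}.$$
Call $F$ *well predicted* if $|\sqrt{a(F)}-\sqrt{z(F)}|\le\lambda$. If it is not, a *correction* multiplies the entries of $z$ in $F$ by $\theta=a(F)/z(F)$ and renormalizes each row.

Corrections keep every $z_{i,\pi(i)}$ positive. In particular, $z(F)=0$ implies $a(F)=0$, so a correction never divides by zero.

Consider the potential $\Phi=\sum_i\ln(1/z_{i,\pi(i)})\ge0$, whose initial value is $m\ln m$. Write $a=a(F)$ and $b=z(F)$, and let $b_i$ be the mass of $F$ in row $i$. With the convention $0\ln0=0$, a correction decreases $\Phi$ by
$$a\ln\theta-\sum_i\ln\bigl(1+(\theta-1)b_i\bigr)\ \ge\ a\ln\frac ab-a+b\ \ge\ (\sqrt a-\sqrt b)^2\ >\ \lambda^2.$$
The first two inequalities use $\ln s\le s-1$, the second with $s=\sqrt{b/a}$ when $a>0$. There are therefore at most $m/\ln m$ corrections in total.

**The answers.** Before running the algorithm, we record the $2m+1$ sets
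$$\varnothing,\qquad \{u_i,v_1,\dots,v_m\},\qquad V\setminus\{u_i\}\qquad(i\in[m]),$$
each with offset $0$. Their images under $T_\pi$ do not depend on $\pi$. They are the sets of size $0$, $1$ and $m-1$.

Number the recorded sets and the subsequent queries together as $S_1,S_2,\dots$. Put
$$T_t=T_\pi(S_t),\qquad Q_t=\{(i,j):u_i,v_j\in S_t\},\qquad h_t=3|T_t|+e_t.$$
Note that $|T_t\setminus T_j|=a(Q_t\setminus Q_j)$.

When query $S_t$ arrives, make corrections until $Q_t\setminus Q_j$ and $Q_j\setminus Q_t$ are well predicted for all $j<t$. The triangle inequality in $\mathbb R^2$ then gives
$$\left|\sqrt{d(T_t,T_j)}-\sqrt{z(Q_t\triangle Q_j)}\right|\le2\lambda\qquad(j<t). \tag{7}$$
Let $l<t$ be the first index minimizing $z(Q_t\triangle Q_l)$. Define
$$s=\sqrt{z(Q_t\triangle Q_l)},\qquad \gamma=\max\{1,\lfloor s-2\lambda\rfloor\},\qquad p=h_l+3z(Q_t\setminus Q_l)-3z(Q_l\setminus Q_t).$$

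By (7), $\sqrt{d(T_t,T_j)}\ge s-2\lambda$ for every $j<t$. Lemma 1 therefore allows us to choose $e_t$ so that (5) still holds and $h_t$ is an integer multiple of $\gamma$. Indeed, the admissible interval always contains an integer, and its length is at least $\gamma$ when $\gamma>1$. We answer the query by substituting $h_t$ into (4).

This choice is close to $p$. If $F$ is either $Q_t\setminus Q_l$ or $Q_l\setminus Q_t$, then $|a(F)-z(F)|\le\lambda(2s+\lambda)$. Also, $|e_t-e_l|\le2(s+2\lambda)$ by (5) and (7). Since $s\le\gamma+1+2\lambda\le4\lambda\gamma$,
$$|h_t-p|\le6\lambda(2s+\lambda)+2(s+2\lambda)\le14\lambda s+10\lambda^2\le66\lambda^2\gamma.$$
Given $p$ and $\gamma$, there are at most $133\lambda^2$ possible values of $h_t$.

**Consistency.** After the last query, use the extension formula of McShane (1934):
$$\bar e(T)=\min_j\bigl(e_j+2d(T,T_j)\bigr).$$
This function is integer-valued and $2$-Lipschitz. It agrees with the chosen offsets, because (5) implies $|e_j-e_l|\le2d(T_j,T_l)$.

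Thus $h_\pi(T)=3|T|+\bar e(T)$ increases by at least $1$ whenever an element is added. The initially recorded sets give it the normalization in Definition 2. It is a height, and $w(\pi,h_\pi)$ produces all our answers.

**Counting.** A correction is specified by $t$, $j$, a choice between the two set differences, and the integer $a(F)\le m$. For large $m$ there are fewer than $m^4$ such specifications. After padding with a blank symbol, the number of possible lists of corrections is at most $(m^4)^{m/\ln m}=\exp(4m)$.

Given this list and the earlier answers, one can compute the next query, $z$, $p$ and $\gamma$ without knowing $\pi$. Each answer then has at most $133\lambda^2$ possibilities. This proves the bound. ∎

### B.4. Proof of Theorem 1

Consider a correct algorithm using $k$ additive queries. We may assume that $k\le m\ln m$ and, by padding, that it always makes exactly $k$ queries. Take the inputs from Proposition 3.

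By Propositions 1 and 2, the algorithm queries at least $m-1$ of the pairs $P_i$, and these determine $\pi$. Thus $\pi$ is determined by the transcript together with the subset of query positions at which a matched pair was queried. Consequently,
$$(m/e)^m\le m!\le2^k\exp(4m)(133\ln^2m)^k,$$
and
$$k\ge\frac{m\ln m-5m}{\ln(266\ln^2m)}=\left(\tfrac14-o(1)\right)\frac{n\ln n}{\ln\ln n}.$$
Equation (3) gives the bound for cut queries. The last claim follows because hypergraph cut functions are symmetric and submodular. ∎

## Appendix C. Proofs for Section 4

### C.1. Proof of Proposition 4

Symmetry is immediate. Rounding down reduces the slack in (1) by less than $2$, while the term $|S|(n-|S|)$ contributes slack exactly $2$. The middle term of $f_w$ is concave in $|S|$. Hence $f_w$ is submodular.

Passing to $f_{w,R}$ lowers the left side of (1) only when $|S|=1$ or $|S|=n-3$, and then by at most $n^2$. In both cases the middle term contributes slack $n^2$. So $f_{w,R}$ is submodular too.

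All values are nonnegative integers bounded by $n^3/2+2n^2+n^2/4\le n^3$. A singleton has $\mathrm{cut}_w=1$, and a set of size between $2$ and $n-2$ has middle term $2n^2$. Thus $\mathrm{opt}(f_w)\ge2n^2$. Finally, $\mathrm{cut}_w(R)=2-2w_{ij}$ gives the bound on $f_{w,R}(R)$. ∎

### C.2. Proof of Lemma 2

Let $p$ and $p'$ be the projections of $y$ onto $K$ and $K'$. The squared distance to $K$ has continuous gradient $2(y-p)$, and similarly for $K'$. Hence $\nabla D(y)=2(p-p')$.

Since $p'\in K$, we have $\|y-p'\|^2\ge\|y-p\|^2+\|p-p'\|^2$. This gives $\|\nabla D\|^2\le4D$. Therefore $\sqrt{D+\eta}$ is $1$-Lipschitz for every $\eta>0$, and we let $\eta\to0$. ∎

### C.3. Proof of Theorem 2

Let $k$ be the number of queries. Put $r=\lfloor m/2\rfloor$, $\beta=(\ln\ln m)/6$ and $\sigma=1/\beta$, where $m$ is large enough that $\sigma\le1$.

Let $\rho_1,\dots,\rho_r$ be independent with density
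$$\varphi(s)=\frac1{2\sigma}e^{-|s-1|/\sigma}.$$
Each has mean $1$ and variance $2\sigma^2$. We use the Poincaré inequality for this product measure (Bobkov and Ledoux 1997):
$$\operatorname{Var}F(\rho)\le4\sigma^2\qquad\text{for every Euclidean $1$-Lipschitz }F:\mathbb R^r\to\mathbb R. \tag{8}$$

Choose a uniformly random injection $x:[r]\to[m]$. Let $y(\rho)$ be the $m\times m$ matrix with entry $\rho_i$ at $(i,x_i)$ and zeros elsewhere. Matrix distances are Euclidean. The variable $\rho$ is used only inside expectations; the adversary never samples it.

**The adversary.** Let $K$ be the polytope of doubly stochastic matrices consistent with the answers so far. If the next query $a$ is constant on $K$, return that constant. Otherwise its range on $K$ is an interval $J$ of positive length. For $t\in J$, define
$$K_t=\{w\in K:\langle a,w\rangle=t\},$$
$$D_t(\rho)=\operatorname{dist}(y(\rho),K_t)^2-\operatorname{dist}(y(\rho),K)^2,\qquad U(t)=\mathbb E_\rho D_t(\rho).$$
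The function $U$ is finite and nonnegative. It is convex, since partial minimization preserves convexity.

Draw the answer $t\in J$ from the density $p(t)\propto\exp(-\beta\sqrt{U(t)})$, and replace $K$ by $K_t$.

**Step 1: Each answer adds little distance.** We show that $\mathbb E_pU\le C\sigma^2$ for an absolute constant $C$.

Let $\tau(\rho)=\langle a,\operatorname{proj}_Ky(\rho)\rangle$, and let $t_0$ be a median of $\tau$. Put
$$F(\rho)=\operatorname{sign}(\tau(\rho)-t_0)\sqrt{D_{t_0}(\rho)}.$$
The function $\tau$ is continuous, and $D_{t_0}$ vanishes wherever $\tau=t_0$. A segment along which the sign changes therefore contains a zero of $D_{t_0}$. Together with Lemma 2, this shows that $F$ is $1$-Lipschitz.

Zero is a median of $F$, and a mean differs from a median by at most the standard deviation. By (8),
$$U(t_0)=\mathbb EF^2\le2\operatorname{Var}F\le8\sigma^2.$$

Let $\mu(s)$ be the length of $\{t\in J:U(t)\le s\sigma^2\}$. For $s\ge9$, convexity shows that contracting this set toward $t_0$ by the factor $1/s$ maps it into $\{U\le9\sigma^2\}$. Thus $\mu(s)\le s\mu(9)$.

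The normalizing integral of $p$ is at least $e^{-3}\mu(9)$. Summing over the regions $j<\sqrt U/\sigma\le j+1$ gives
$$\frac{\mathbb E_pU}{\sigma^2}\le9+e^3\sum_{j\ge3}(j+1)^4e^{-j}=:C.$$

**Step 2: Many hidden entries remain large.** Let $X=\mathbb E_\rho y(\rho)$ be the $0/1$ matrix of $x$. Filling the block of its unused rows and columns with $1/(m-r)$ produces a doubly stochastic matrix. Initially, therefore,
$$\mathbb E_\rho\operatorname{dist}(y(\rho),K)^2\le1+2\sigma^2r.$$
An answer $t$ increases the left side by $U(t)$.

Let $w$ be the projection of $X$ onto the final polytope. By Step 1 and Jensen's inequality for the squared distance,
$$\mathbb E\|X-w\|^2\le1+2\sigma^2r+C\sigma^2k.$$
Choose $i\in[r]$ uniformly and independently of everything else. Take $c=1/(324C)$. Since $r\ge m/3$, Markov's inequality gives
$$\Pr[w_{i,x_i}<1-\delta]\le\frac{1+2\sigma^2r+C\sigma^2k}{\delta^2r}\le\frac13+o(1). \tag{9}$$

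**Step 3: An answer depends little on individual hidden entries.** Fix $x$ and any history. Define $U_i(t)$ as $U(t)$, but with $\rho_i$ replaced by $0$. Let $p_i(t)\propto\exp(-\beta\sqrt{U_i(t)})$ on $J$. For a given history, $p_i$ does not depend on $x_i$.

Put $\kappa(s)=\Pr[\rho_i>s]$ for $s\ge0$ and $\kappa(s)=-\Pr[\rho_i<s]$ for $s<0$. Integrating along the $i$th coordinate gives
$$U(t)-U_i(t)=\int\kappa(s)\,\mathbb E\bigl[\partial_iD_t(\rho)\mid\rho_i=s\bigr]\,ds.$$
Outside $[0,1]$ we have $|\kappa|=\sigma\varphi$. On $[0,1]$ we have $\kappa^2/\varphi\le2\sigma e^\beta$. Hence $\int\kappa^2/\varphi\le3e^\beta$. Cauchy–Schwarz and Lemma 2 now yield
$$\sum_i\bigl(U(t)-U_i(t)\bigr)^2\le3e^\beta\,\mathbb E\|\nabla D_t\|^2\le12e^\beta U(t).$$

Set $\Delta_i=\sqrt U-\sqrt{U_i}$. The preceding inequality implies $\sum_i\Delta_i(t)^2\le12e^\beta$ for every $t$. Since $\sqrt{D_t}$ is $1$-Lipschitz, the triangle inequality in $L_2$ also gives $|\Delta_i(t)|\le(\mathbb E\rho_i^2)^{1/2}\le2$.

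We have $p_i\propto p\,e^{\beta\Delta_i}$. The Kullback–Leibler divergence therefore satisfies
$$\begin{aligned}
\mathrm{KL}(p\|p_i)&=\ln\mathbb E_pe^{\beta\Delta_i}-\beta\,\mathbb E_p\Delta_i\\
&\le\mathbb E_p\bigl[e^{\beta\Delta_i}-1-\beta\Delta_i\bigr]\le\tfrac12\beta^2e^{2\beta}\,\mathbb E_p\Delta_i^2.
\end{aligned}$$
Summing over $i$,
$$\sum_i\mathrm{KL}(p\|p_i)\le6\beta^2e^{3\beta}=6\beta^2\sqrt{\ln m}. \tag{10}$$

**Step 4: Few hidden entries are listed.** Let $\mathbb P$ be the joint law of $i$, $x$ and the transcript. Let $\mathbb Q$ be the law obtained by using $p_i$ in place of $p$ at every query. The chain rule and (10) give
$$\mathrm{KL}(\mathbb P\|\mathbb Q)\le\frac{6k\beta^2\sqrt{\ln m}}r=o(\ln m).$$

Let $\mathcal A$ be the event that $(i,x_i)$ is listed and row $i$ has at most $\sqrt m$ listed positions. Under $\mathbb Q$, condition on $i$, the transcript, and the other coordinates of $x$. Then $x_i$ is uniform on $m-r+1\ge r$ values. Hence $\mathbb Q(\mathcal A)\le\sqrt m/r$. The data processing inequality gives
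$$\mathbb P(\mathcal A)\ln\frac r{\sqrt m}\le\mathrm{KL}(\mathbb P\|\mathbb Q)+\ln2,$$
so $\mathbb P(\mathcal A)=o(1)$.

Under $\mathbb P$, the index $i$ is independent of the list, and at most $\sqrt m\ln m$ rows have more than $\sqrt m$ listed positions. Therefore $(i,x_i)$ is listed with probability $o(1)$.

Together with (9), this gives an outcome in which $w_{i,x_i}\ge1-\delta$ and $(i,x_i)$ is not listed. The matrix $w$ is consistent with every answer, so the algorithm misses this entry on input $w$. ∎

### C.4. Proof of Theorem 3

Put $\delta=\varepsilon/8$, and suppose that the algorithm makes $k\le c\delta^2m(\ln\ln m)^2$ queries. Run it on $f_w$, answering each value query with one linear query to $w$. List $(i,j)$ whenever $\{u_i,v_j\}$ or its complement is queried or returned. The list has at most $k+1\le m\ln m$ positions.

Theorem 2 provides $w$ and an unlisted $R=\{u_i,v_j\}$ with $w_{ij}\ge1-\delta$. The algorithm has the same transcript and output on $f_w$ and $f_{w,R}$. If it returns a set, that set has value at least $2n^2$ under both functions. If it returns a number, correctness on $f_w$ forces the number to be at least $2n^2$.

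For large $n$, however, Proposition 4 gives
$$(2-\varepsilon)\,\mathrm{opt}(f_{w,R})\le(2-\varepsilon)\bigl((1+\varepsilon/4)n^2+2n\bigr)<2n^2.$$
So the algorithm fails on $f_{w,R}$. ∎

## Appendix D. Proofs for Section 5

### D.1. Proof of Corollary 1

Suppose that the algorithm uses at most $k\le m\ln m$ additive queries on inputs satisfying the promise. On other inputs, stop it after $k$ queries. The proof of Theorem 1 uses correctness only on $w(\pi,h_\pi)$ and on its perturbations from Proposition 1.

Replace each of these hypergraphs by a nonnegative weight vector that preserves:

- $\mathrm{in}(S)$ for the $k$ queried sets;
- $\mathrm{in}(S)$ for $V$, all $P_i$, all $V\setminus P_i$, and all complements of singletons;
- the sum $\sum_{S\in\mathcal O}\mathrm{in}(S)$.

These are $k+2n+2$ linear equations. A basic feasible solution has at most that many nonzero weights, which is at most $n\ln n$ for large $n$.

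The replacement preserves the transcript and the cut values of all singletons and matched pairs. By (6), every other bipartition has score less than $H$, even after the unit perturbation. The minimum cuts and their value are thus unchanged, and the proof of Theorem 1 applies. ∎

### D.2. Proof of Corollary 2

Take $\delta=1/(4\alpha)$ and run the algorithm on the bipartite graph of a doubly stochastic matrix. For each $i$, list an index $j$ with the largest estimated minimum $u_i$–$v_j$ cut value.

Suppose that $w_{ij}\ge1-\delta$. The estimate for $j$ is then at least $1-\delta\ge3/4$. For any $j'\ne j$, the set $\{u_i,v_j\}$ separates $u_i$ from $v_{j'}$ and has cut value at most $2\delta$. The estimate for $j'$ is therefore at most $2\alpha\delta=1/2$.

Our list of $m$ positions thus contains every entry of size at least $1-\delta$, and Theorem 2 gives the bound. ∎
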